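\documentclass[a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\dist}{dist}

\title{Uniqueness and Regularity of Calibrated Local-Stochastic Volatility Models}
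\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The calibration of a local-stochastic volatility model to all European options leads to a McKean--Vlasov equation with a conditional expectation in its diffusion coefficient. We prove that this equation is globally well posed when the stochastic variance is bounded above and below and the initial log-price has a log-Lipschitz density. There is no smallness condition and no regularisation. The variance may be non-Markovian or rough, and the correlation is arbitrary in $(-1,1)$. The solution is strong and unique, its leverage function is H\"older continuous, and the error of any other leverage function is bounded by its calibration residual. For a deterministic initial price we prove regularity and strong existence, and, for a class of variances that includes truncated diffusions and Markov chains, that solutions cannot branch at a positive time. The main step is a regularity theorem of De Giorgi--Nash type, obtained from the Stieltjes transform of the conditional law of the variance.

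\bigskip
\noindent\textbf{Mathematics Subject Classification (2020):} 60H10, 35B65, 91G20

\noindent\textbf{Keywords:} volatility calibration, McKean--Vlasov equation, uniqueness, H\"older regularity
\end{abstract}

\section{Introduction}

Starting from the work of Guo and Loeper \cite{GL} on exact calibration, we ask whether option prices determine the model that is calibrated to them. In \cite{GL}, calibration is a semimartingale optimal transport problem: among all models that match the given prices, one minimises a convex cost. The method is presented there as a generalisation of local-stochastic volatility (LSV) calibration. It is developed in that direction in \cite{GLW}, and its well-posedness for finitely many prices is studied in \cite{CCLR}. In the original LSV problem there is no cost function to select a solution. One fixes a variance process $V$ and multiplies it by a function of time and spot, the leverage function, so as to match all European prices. If $\sigma$ is Dupire's local volatility \cite{Dup}, Gy\"ongy's theorem \cite{Gy} leads to the following equation for the price $S=e^X$:
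\begin{equation}\label{MV}
dS_t=S_t\,\sigma(t,X_t)\sqrt{\frac{V_t}{\E[V_t\,|\,X_t]}}\,dW_t .
\end{equation}

Equation \eqref{MV} is the basis of the particle method of Guyon and Henry-Labord\`ere \cite{GHL}, and its well-posedness is a long-standing problem. Abergel and Tachet \cite{AT} obtained short time existence in a perturbative regime. Jourdain and Zhou \cite{JZ} proved weak existence when $V$ takes finitely many values, under a restriction on these values. Lacker, Shkolnikov and Zhang \cite{LSZ} proved existence and uniqueness of stationary solutions of a related equation with independent noises. Djete \cite{Dj} proved existence for an equation regularised by the density of $X$. The closest uniqueness result is that of Mustapha \cite{Mu}. It concerns a regularised equation with small initial data, in which $V$ is constant in time and takes finitely many values in a small range. Other regularisations and discretisations are analysed in \cite{BBBS,FJWZ}. The recent paper \cite{BBHS} lists the general problem as open.

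The obstacle to uniqueness is regularity. The leverage function of a weak solution is only known to be measurable. Even when $V$ takes finitely many values, the forward equation is a strongly coupled parabolic system, and the general theory of such systems gives only partial regularity (see, e.g., \cite{BRZ}). We show that for \eqref{MV} there are no singular points, however wide the range of $V$. Uniqueness, stability and strong solvability are then deduced from this fact.

The results have two limitations. The variance must be bounded above and below, so the usual models are covered after imposing a cap and a floor, at arbitrary levels. Also, for a deterministic initial price we obtain full uniqueness only when $V$ is deterministic on an initial time interval, which may be arbitrarily short.

Section 2 sets up the problem and gives examples. Section 3 states the results in Theorem \ref{main} and proves them. Section 4 draws the consequences for exotic derivatives. Three auxiliary lemmas are proved in the Appendix.

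\section{Calibration of the leverage function}

\subsection{Preliminaries}

Fix $T>0$ and $\rho\in(-1,1)$. Let $\GG=(\G_t)_{t\le T}$ be a filtration satisfying the usual conditions, $B$ a $\GG$-Brownian motion and $V$ a $\GG$-progressive process. Let $X_0$ be a random variable and $B^\perp$ a Brownian motion, with $X_0$, $B^\perp$ and $\G_T$ independent. Set $W=\rho B+\sqrt{1-\rho^2}B^\perp$, and let $\FF$ be the augmented filtration generated by $\GG$, $X_0$ and $B^\perp$.

A \emph{weak solution} of an SDE driven by $W$ is a solution on a filtered extension of this space in which $\FF$-martingales remain martingales. This is the usual notion when $\GG$ is generated by Brownian motions. A solution is \emph{strong} if it is $\FF$-adapted.

We write $z=(t,x)$, $d(z,z')=|t-t'|^{1/2}+|x-x'|$, and
\[
Q_r(z)=(t-r^2,t]\times(x-r,x+r),\qquad \mo(a,Q)=\inf_{k\in\R}\frac1{|Q|}\int_Q|a-k|,
\]
with $Q_r=Q_r(0)$. We use Campanato's criterion: if the mean oscillation of a function on the cylinders $Q_r(z)$ is $O(r^\alpha)$, uniformly in $z$, then it has a version which is $\alpha$-H\"older for $d$. This also holds for functions with values in a Hilbert space. The letter $C$ denotes a constant that may change from line to line.

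The following statement is the variational theory of linear SPDEs \cite{KR}. Its coercivity condition holds because $|\rho|<1$.

\begin{proposition}\label{spde}
Let $A>0$ and $b$ be progressive random fields with $A$, $1/A$ and $b$ bounded, and let $|\rho_t|\le|\rho|$. For square integrable adapted data $Y(0),f_1,f_2,f_3$, the equation
\[
dY=[\partial_x(AY_x+f_1)+bY_x+f_2]\,dt-[\rho_t\sqrt{2A}\,Y_x+f_3]\,dB_t
\]
has a unique adapted solution in $L^2(\Omega;C_tL^2_x\cap L^2_tH^1_x)$. Its norm is bounded by a constant times the $L^2$ norms of the data. It\^o's formula applies to $\norm{\chi Y}^2_{L^2}$ for smooth cutoffs $\chi$. The same holds with the measure $\sech^2x\,dx$ in place of $dx$.
\end{proposition}

By linearity, these estimates also hold conditionally on the $\sigma$-algebra at the starting time.

\subsection{Problem formulation}

\begin{assumption}\label{ass}
(i) $\sigma\in C_b^\infty([0,T]\times\R)$ and $\inf\sigma>0$.\\
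(ii) $V$ takes values in an interval $[\underline v,\overline v]\subset(0,\infty)$. There are $H\in(0,\frac12]$ and $\G_s$-measurable variables $\Xi_s\ge0$ with $\sup_s\E\,\Xi_s^{2/H}<\infty$ such that
\[
\E[|V_t-V_s|^2\,|\,\G_s]\le\Xi_s^2\,(t-s)^{2H},\qquad s\le t.
\]
(iii) Either \textbf{(L)} $X_0$ has a density $p_0$ with $\log p_0$ Lipschitz, or \textbf{(D)} $X_0=0$.
\end{assumption}

We say that $\Xi$ is \emph{bounded} if $\Xi_s$ can be taken to be a constant. Put $c=\sigma^2/2$. Fix $\Lambda\ge2$ so that $J_0=[\Lambda^{-1},\Lambda]$ contains all values of $v$, $c$ and $c/v$ for $v\in[\underline v,\overline v]$. A \emph{leverage function} is a Borel map $a:[0,T]\times\R\to J_0$. The associated model is
\begin{equation}\label{sde}
dX_t=-a(t,X_t)V_t\,dt+\sqrt{2a(t,X_t)V_t}\,dW_t .
\end{equation}
Let $P=P^a$ be the solution, in the weighted space of Proposition \ref{spde}, of the conditional forward equation (see also \cite{Lu})
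\begin{equation}\label{fwd}
dP=[\partial_x(aVp)+aVp]\,dt-\rho\sqrt{2aV}\,p\,dB_t,\qquad p=\partial_xP,
\end{equation}
with $P(0,x)=\P(X_0\le x)$.

\begin{lemma}\label{cond}
Let $V$ be any progressive process with values in $J_0$.\\
(i) If $a^n\to a$ and $V^n\to V$ locally in measure, all with values in $J_0$, then the solutions of \eqref{fwd} converge in the weighted space.\\
(ii) $P(t,\cdot)$ is the distribution function of a random probability measure $\mu_t$. In case (D), $\E\mu_t(\{|x|\ge L\})\le Ce^{-L^2/C}$.\\
(iii) If $X$ is a weak solution of \eqref{sde}, then $\mu_t$ is the law of $X_t$ given $\G_t$.
\end{lemma}
\begin{proof}
The proof is in Appendix \ref{app1}.
\end{proof}

\begin{definition}
The \emph{residual} of a leverage function is $\RR(a)=a\,\E[Vp]-c\,\E p$. The function $a$ is \emph{calibrated} if $\RR(a)=0$ almost everywhere.
\end{definition}

By Lemma \ref{cond} (iii), the weak solutions of \eqref{MV} are exactly the weak solutions of \eqref{sde} with $a$ calibrated. For these, $a(t,x)=c(t,x)/\E[V_t|X_t=x]$.

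Let $\bar p$ be the marginal density of the local volatility model, that is, of \eqref{sde} with $a=c$ and $V=1$. Put $\bar q=c\bar p$, so that $\partial_t\bar p=\bar q_{xx}+\bar q_x$. The function $Y=\E P^a-\int_{-\infty}^x\bar p$ solves $\partial_tY=(\partial_x+1)(cY_x+\RR(a))$ with $Y(0)=0$. Hence
\begin{equation}\label{res}
\norm{\E p-\bar p}_{L^2}+\norm{a\,\E[Vp]-\bar q}_{L^2}\le C\norm{\RR(a)}_{L^2},
\end{equation}
with norms on $[0,T]\times\R$. In particular, a calibrated $a$ satisfies $\E\mu_t=\bar p(t,x)dx$ for $t>0$, and $a\,\E[Vp]=\bar q$.

\subsection{Examples}

\begin{example}[Non-Markovian and rough variance]
Let $V=f(Y)$, where $f:\R^m\to[\underline v,\overline v]$ is Lipschitz and $Y$ is an adapted process whose $H$-H\"older seminorm $[Y]_H$ has a moment of order $2/H$. Assumption \ref{ass} (ii) holds with $\Xi_s^2=C\,\E[[Y]_H^2|\G_s]$. This covers the Heston, multi-factor Bergomi and rough Bergomi variances with a cap and a floor. The condition $|\rho|<1$ says that $W$ is not spanned by the Brownian motions that drive $Y$.
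\end{example}

\begin{example}[Diffusions and regime switching]
Let $V=(Y\vee\underline v)\wedge\overline v$, where $Y$ is a one-dimensional diffusion with locally bounded coefficients, such as the Heston or SABR variance. Then $V$ is a Lipschitz function of an It\^o process with bounded coefficients, so $\Xi$ is bounded with $H=\frac12$. The same conclusion holds when $V$ is a finite Markov chain with arbitrary positive values.
\end{example}

Case (L) includes Laplace and logistic laws of arbitrarily small variance.

\section{Main results}

\subsection{Summary of main results}

\begin{theorem}\label{main}
Suppose that Assumption \ref{ass} holds.

\noindent(i) \textbf{Regularity:} Every calibrated leverage function $a$ has a version that is locally H\"older continuous on $(0,T]\times\R$, with an exponent depending only on $\Lambda$ and $H$. Moreover $\partial_xa\in L^2_{\rm loc}((0,T]\times\R)$. In case (L), $a$ is uniformly H\"older continuous on $[0,T]\times\R$.

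\noindent(ii) \textbf{Uniqueness:} In case (L) there is at most one calibrated leverage function. In case (D) with $\Xi$ bounded, two calibrated leverage functions that agree on $[0,t_*]\times\R$ for some $t_*>0$ agree on $[0,T]\times\R$. In particular, there is then at most one if $V$ is deterministic on $[0,t_*]$.

\noindent(iii) \textbf{Stability:} In case (L), let $a$ be calibrated. For each $K>0$ there is $C_K$ such that every leverage function $\tilde a$ satisfies
\[
\norm{\tilde a-a}_{L^2([0,T]\times[-K,K])}\le C_K\norm{\RR(\tilde a)}_{L^2([0,T]\times\R)} .
\]

\noindent(iv) \textbf{Strong solutions:} A calibrated leverage function exists. For each calibrated $a$, equation \eqref{sde} has a strong solution, and every weak solution coincides with it. Consequently, in case (L), equation \eqref{MV} has a strong solution which is unique pathwise and in law. The same holds in case (D) if $\Xi$ is bounded and $V$ is deterministic near $t=0$.
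\end{theorem}

\begin{remark}
The idea behind (i) is as follows. On a small scale the drift is negligible, $V$ is almost constant in time, and $\bar p,\bar q$ are almost constant. If this were exact, then for each complex $\lambda\notin J_0$ the function $g_\lambda=\E[\frac{V}{V-\lambda}p]$ would solve the \emph{scalar} equation
\[
\partial_tg_\lambda=\lambda\,\partial_{xx}(ag_\lambda).
\]
For $\lambda>0$, all solutions of this equation look, near a point, like multiples of one positive solution. So $\arg g_{\lambda+i0}$ should be nearly constant in $(t,x)$, and these arguments determine $\E[V|X]$. The reasoning fails if the positive solution blows up like a power, which can happen for measurable $a$. However, the blow-up exponent is analytic in $\lambda$. It vanishes for small $\lambda$, where $g_\lambda$ is itself bounded above and below. It therefore vanishes for all $\lambda>0$.
\end{remark}

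\begin{remark}
Several tools are borrowed. The algebra behind $g_\lambda$ is familiar from the conservation laws of chromatography \cite{Te}. The recovery of a moment from the argument of a Stieltjes transform goes back to Markov and Krein \cite{KN}. Proposition \ref{lin} (b) is a form of the H\"older estimate for normalised adjoint solutions \cite{Ba,Es}, and we prove it by the method of Hairer and Mattingly \cite{HM}. Part (c) adapts the idea behind the analyticity of Lyapunov exponents of positive operators \cite{Ru,Rug}. Lemma \ref{dens} is a Schauder estimate in the spirit of \cite{DL}.
\end{remark}

\subsection{Local scales}\label{scales}

Let $a$ be calibrated. In case (L) we avoid a separate boundary argument by extending the solution to $t\in[-1,0)$. There we set $\G_t=\G_0$, $V_t=V_0$, $\Xi_t=\Xi_0$, $c=c(0,\cdot)$, $a=c/\E V_0$ and $p=\bar p=p_0$. Then, at all times,
\begin{equation}\label{fwd2}
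dP=[\partial_x(aVp)+bp]\,dt-\rho_t\sqrt{2aV}\,p\,dB_t,\qquad \E p=\bar p,\quad a\,\E[Vp]=\bar q .
\end{equation}
Here $\rho_t=\rho\I_{t>0}$, while $b=aV$ for $t\ge0$ and $b=-V_0\,\partial_x(ap_0)/p_0$ for $t<0$. Note that $b$ is bounded.

Our estimates are uniform over a region $\OO$ of one of three types:
\begin{itemize}
\item[(O1)] $[t_*,T]\times\R$ with $t_*>-1$, in case (L);
\item[(O2)] $[t_*,T]\times\R$ with $t_*>0$, in case (D) with $\Xi$ bounded;
\item[(O3)] $[t_*,T]\times[-K,K]$ with $t_*>0$, in case (D).
\end{itemize}
Put $\ell(x)=\ell_0$ in case (L) and $\ell(x)=\ell_0(1+|x|)$ in case (D), where $\ell_0\ge1$ is a large constant depending on $\OO$. Given $z_0=(t_0,x_0)$, we write $\ell=\ell(x_0)$.

\begin{lemma}\label{market}
For $z_0\in\OO$, $t_0-\ell^{-2}\le t\le t_0$, $x\in\R$ and $f\in\{\bar p,\bar q\}$,
\[
|f(z)/f(z_0)-1|\le e^{\ell\,d(z,z_0)}-1 .
\]
Moreover $\norm{\partial_t\bar p(t)}_{L^1}\le C/t$ for $t>0$, and $C^{-1}p_0\le\bar p\le Cp_0$ in case (L).
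\end{lemma}
\begin{proof}
The proof is in Appendix \ref{app2}.
\end{proof}

For $z_0\in\OO$ and $R\le1/(4\ell)$, the \emph{zoom at $(z_0,R)$} replaces $(t,x)$ by $(t_0+R^2t,x_0+Rx)$, divides $p,\bar p,\bar q$ by $\bar p(z_0)$, and divides $P,\mu$ by $R\bar p(z_0)$. We keep the same letters for the new objects. They satisfy \eqref{fwd2} with a rescaled Brownian motion and with $b$ multiplied by $R$. In the zoom, define the local mass
\[
M_t=\int\sech x\,\mu_t(dx)>0 .
\]

\begin{lemma}\label{zoom}
In the zoom at $(z_0,R)$, for $-1\le s\le t\le0$,
\begin{gather}
|b|\le CR,\qquad|\bar p-1|+|\bar q-\bar q(0)|\le C\ell R\,e^{|x|/2},\label{z1}\\
\E M_t\le C,\qquad\E[M_t^2|\G_s]\le CM_s^2,\label{z2}\\
\E[\Xi_sM_s]\le CR^{-H},\qquad\E[|V_t-V_s|M_t]\le CR^H.\label{z3}
\end{gather}
\end{lemma}
\begin{proof}
Lemma \ref{market} gives \eqref{z1}, and hence the bound on $\E M_t$. By \eqref{fwd2}, the drift and the volatility of $M$ are bounded by $CM$, which gives the rest of \eqref{z2}.

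The first bound in \eqref{z3} is clear for (O2). In the other two cases we claim that $\E M_s^2\le CR^{-2}$. For (O3) we simply have $M_s\le C/R$. For (O1), in the original variables,
\[
R\bar p(z_0)M_s\le N_s:=\int\sech(2\ell_0(x-x_0))\,\mu_s(dx).
\]
As in \eqref{z2}, $\E N_s^2\le CN_0^2\le Cp_0(x_0)^2\le C\bar p(z_0)^2$, which proves the claim. The H\"older and Cauchy--Schwarz inequalities now give
\[
\E[\Xi_sM_s]\le\E[\Xi_s^{1/H}M_s]^H\,\E[M_s]^{1-H}\le CR^{-H}.
\]
Finally, the conditional Cauchy--Schwarz inequality gives $\E[|V_t-V_s|M_t]\le CR^{2H}\E[\Xi_sM_s]$.
\end{proof}

\subsection{A linear equation with a spectral parameter}

In this subsection $a:\R^2\to J_0$ is any Borel function, and constants depend only on $\Lambda$ and on their subscripts. Put
\[
J=[(4\Lambda)^{-1},4\Lambda],\qquad \HH=\{\psi:\psi\cosh\in H^1(\R)\}.
\]

For $\operatorname{Re}\lambda>0$, the problem $u_\tau=\lambda au_{xx}+f$, $u(0)=\psi\in H^1$, $f\in L^2$, has a unique solution in $W^{1,2}_2$ on bounded time intervals. This follows by multiplying by $\bar u_{xx}$ and using the method of continuity. Conjugation by $\cosh x$ adds only bounded lower order terms. Hence, locally uniformly in $\lambda$,
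\begin{equation}\label{w22}
\sup_\tau\norm{u(\tau)}_\HH+\norm{e^{|x|}(u_x,u_{xx},u_\tau)}_{L^2}\le C\big(\norm\psi_\HH+\norm{e^{|x|}f}_{L^2}\big),
\end{equation}
and the solution operator is holomorphic in $\lambda$. The same computation with a cutoff bounds $\norm{u_x(\tau)}_{L^2(x-1,x+1)}$ by $C\sup|u|$ over $[\tau-1,\tau]\times[x-2,x+2]$, if $f=0$ there.

For $\lambda\in J$, approximation of $a$ by smooth functions gives the comparison principle. It also gives the Harnack inequality of Krylov and Safonov \cite{KS}: if $u\ge0$ and $f=0$ for times greater than $\tau_1-\frac12$, and $1\le\tau_2-\tau_1\le3$, then
\begin{equation}\label{harn}
\sup_{[-K,K]}u(\tau_1,\cdot)\le C_K\inf_{[-K,K]}u(\tau_2,\cdot).
\end{equation}

Let $r=2^{-n}$ with $n\ge2$. Write $\langle f,g\rangle_r=|Q_r|^{-1}\int_{Q_r}fg$ and $\norm f_r^2=\langle f,\bar f\rangle_r$. For $f\in L^2(Q_r)$, extended by zero, let $\phi$ solve
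\begin{equation}\label{back}
\phi_t+\lambda a\phi_{xx}=-f\quad\text{for }t<0,\qquad\phi(0,\cdot)=0 .
\end{equation}
Define $S_\lambda f=|Q_r|^{-1}\phi(-1,\cdot)$ and $F(\lambda)=(S_\lambda1)(0)$.

\begin{proposition}\label{lin}
There are $\gamma\in(0,1)$, $C$, and a connected complex neighbourhood $\mathcal U$ of $J$, all depending only on $\Lambda$, such that:\\
(a) For $s\in J$, $\ C^{-1}F(s)\I_{[-1,1]}\le S_s1\le CF(s)e^{-|x|}$.\\
(b) For $s\in J$ there is a nonnegative $w_s\in L^2(Q_r)$ such that, for all real $f$,
\[
|S_sf-\langle f,w_s\rangle_r\,S_s1|\le Cr^\gamma F(s)\norm f_r\,e^{-|x|}.
\]
(c) On $\mathcal U$, $F$ is holomorphic, has no zeros, and satisfies $|F|\le Cr^{-3/2}$.
\end{proposition}

\begin{proof}
Put $u(\tau,y)=r^{-2}\phi(-r^2\tau,ry)$. It solves a forward equation with a source supported in $[0,1]\times[-1,1]$, of $L^2$ norm $\sqrt2\norm f_r$. Consider the slices $u_k(y)=u(4^k,2^ky)$, $k\ge0$. Then $S_\lambda f=r^2|Q_r|^{-1}u_n$ and $u_{k+1}=\LL_k^\lambda u_k$. Here $\LL^\lambda_k\psi(y)=v(4,2y)$, where $v$ solves the homogeneous equation with a rescaled coefficient and $v(1,\cdot)=\psi$.

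Fix $s\in J$ and write $\LL_k=\LL_k^s$. Put $\zeta(y)=e^{-|y|}$ and $\norm\psi_*=\sup|\psi|/\zeta\le C\norm\psi_\HH$. The supersolution $e^{C\tau}\sech y$ and the interior estimate give
\begin{equation}\label{smooth}
|\LL_k\psi|\le C_0\norm\psi_*\,\zeta^2,\qquad\norm{\LL_k\psi}_\HH\le C\norm\psi_* .
\end{equation}

\emph{Step 1: the positive solution.} Let $h_k$ be the slices for $f=1$ and $\lambda=s$. By \eqref{w22}, $\norm{h_0}_*\le C$. The subsolution $(\tau\wedge1)e^{-C\tau}\cos(\pi y/2)$ on $|y|<1$ gives $h_1(0)\ge C^{-1}$. By \eqref{harn},
\begin{equation}\label{harn2}
\sup_{[-K,K]}h_k\le C_K\inf_{[-K,K]}h_{k+1},\qquad k\ge1 .
\end{equation}
We use \eqref{smooth} for $|y|>K$ and \eqref{harn2} for $|y|\le K$, and find
\[
\norm{h_{k+1}}_*\le C_0e^{-K}\norm{h_k}_*+e^KC_K\,h_{k+2}(0),\qquad k\ge0 .
\]
Also $h_{k+1}(0)\le C_1h_{k+2}(0)$. Thus $n_k=\norm{h_k}_*/h_{k+1}(0)$ satisfies $n_{k+1}\le C_0C_1e^{-K}n_k+e^KC_K$. Taking $K$ large shows that $n_k\le C$. Together with \eqref{smooth} and \eqref{harn2}, this gives, for $k\ge1$,
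\[
h_k\le Ch_k(0)\zeta^2,\qquad C^{-1}\le\frac{h_{k+1}(0)}{h_k(0)}\le C,\qquad\inf_{[-K,K]}h_{k+1}\ge C_K^{-1}h_{k+1}(0).
\]
This proves (a). Put $\hat h_k=h_k/h_k(0)$ and $\hat\LL^\lambda_k=\frac{h_k(0)}{h_{k+1}(0)}\LL^\lambda_k$. Then $\hat\LL_k\hat h_k=\hat h_{k+1}$ and $\norm{\hat h_k}_\HH\le C$.

\emph{Step 2: contraction.} Let $k\ge1$ and $h=\hat h_{k+1}$. By \eqref{smooth} and Step 1, there is $A>0$, depending only on $\Lambda$, with $\hat\LL_k\zeta\le\frac12\zeta+Ah$. Choose $K$ so that $16Ah\le\zeta$ outside $[-K,K]$.

Let $\beta>0$ and let $\psi\in H^1$ be real with $|\psi|\le G:=\hat h_k+\beta\zeta$. Consider the positive functional $\nu(\psi)=v(2,0)$. By \eqref{harn}, $\nu(G)\ge\nu(\hat h_k)\ge C^{-1}$. Changing the sign of $\psi$ if necessary, we may assume that $\nu(G-\psi)\ge C^{-1}$. Then \eqref{harn} gives
\[
\hat\LL_k(G-\psi)\ge C_K^{-1}\I_{[-K,K]}\ge4A\beta h-\tfrac14\beta\zeta,
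\]
provided that $\beta$ is small. We fix such a $\beta$, with $A\beta\le\frac14$. Since $\hat\LL_kG\le(1+A\beta)h+\frac12\beta\zeta$ and $\hat\LL_k(G+\psi)\ge0$, we obtain
\[
|\hat\LL_k\psi+2A\beta h|\le(1-A\beta)h+\tfrac34\beta\zeta\le\vartheta\,(h+\beta\zeta),\qquad\vartheta:=1-A\beta .
\]
Iterate this estimate, and use the second bound of \eqref{smooth} in the last step. For any $\psi\in\HH$, real or complex, $\psi_m=\hat\LL_{k+m-1}\cdots\hat\LL_k\psi$ then satisfies
\begin{equation}\label{contr}
|\psi_m(0)|\le A'\norm\psi_\HH,\qquad\norm{\psi_m-\psi_m(0)\hat h_{k+m}}_\HH\le A'\vartheta^m\norm\psi_\HH ,
\end{equation}
where $A'$ depends only on $\Lambda$.

Take $k=1$, $m=n-1$ and $\psi=u_1$, so that $\norm\psi_\HH\le C\norm f_r$. This gives (b) with $2^{-\gamma}=\vartheta$, where $w_s$ represents the positive functional $f\mapsto(S_sf)(0)/F(s)$.

\emph{Step 3: complex parameters.} Put $\eta=1/(4A')$ and fix $m$ with $A'\vartheta^m\le\frac14$. Let $\mathcal C_k$ be the set of nonzero complex multiples of the functions $\hat h_k+\psi$ with $\psi(0)=0$ and $\norm\psi_\HH\le\eta$. For such $\psi$, put $\xi_j=\hat\LL^\lambda_{k+j-1}\cdots\hat\LL^\lambda_k(\hat h_k+\psi)$. When $\lambda=s$, \eqref{contr} gives
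\[
|\xi_j(0)-1|\le\tfrac14\quad(j\le m),\qquad\norm{\xi_m-\xi_m(0)\hat h_{k+m}}_\HH\le\tfrac14\eta .
\]
By \eqref{w22}, $\norm{\hat\LL^\lambda_k-\hat\LL_k}_{\HH\to\HH}\le C|\lambda-s|$. So the same bounds hold with $\frac12$ in place of $\frac14$ when $|\lambda-s|$ is below a threshold depending only on $\Lambda$. For these $\lambda$, a block of $m$ steps maps $\mathcal C_k$ into $\mathcal C_{k+m}$, and the intermediate slices do not vanish at $0$. After lowering the threshold, the slice $u_1$ for $f=1$ lies in $\mathcal C_1$. Hence $F(\lambda)\ne0$. The other claims in (c) follow from \eqref{w22}.
\end{proof}

\subsection{Regularity}

The next proposition is the central estimate. It uses no property of $V$ other than those in its statement.

\begin{proposition}\label{core}
There are $r_0$ and $C$, depending only on $\Lambda$, with the following property. Let \eqref{fwd2} hold on $[-1,0]\times\R$, with $p\ge0$ and with $a,V$ taking values in $J_0$. Let $U$ be a $\G_{-1}$-measurable variable with values in $J_0$. Let $r=2^{-n}\le r_0$ and $\varepsilon=r^{15}$. If
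\[
|b|\le\varepsilon,\qquad|\bar p-1|+|\bar q-\bar q(0)|\le\varepsilon e^{|x|/2},\qquad\int_{-1}^0\E[|V_t-U|M_t]\,dt\le\varepsilon,
\]
then $\mo(a,Q_r)\le Cr^{\gamma/5}$.
\end{proposition}

\begin{proof}
Define probability measures $\nu_z$ on $J_0$ by disintegration,
\[
\E[\I_{U\in dv}\,\mu_t(dx)]=\nu_z(dv)\,\bar p(z)\,dx .
\]
For $\lambda\in\mathbb C\setminus J_0$ put
\[
G_\lambda(z)=\int\frac{v}{v-\lambda}\,\nu_z(dv),\qquad g_\lambda=\bar p\,G_\lambda,\qquad m(z)=\int v\,\nu_z(dv).
\]
The function $\Delta=\E[|V-U|p]$ satisfies $\Delta\le Ce^{|x|/2}$ and $\iint e^{-|x|}\Delta\le\varepsilon$. Hence $\norm{e^{-|x|}\Delta}_{L^2}\le C\sqrt\varepsilon$.

\emph{Step 1: a representation formula.} Let $s\in J$ and $|\lambda|=s$, and let $\phi$ solve \eqref{back} with the real parameter $s$. Test the equation for $p$ against $\phi$, multiply by the $\G_{-1}$-measurable weight $U/(U-\lambda)$, and take expectations. This is justified by approximating $\phi$ with test functions in the norm \eqref{w22}, since $\bar p\le2e^{|x|/2}$. The result is
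\[
\iint fg_\lambda-\int g_\lambda(-1,x)\phi(-1,x)\,dx=\E\iint\frac U{U-\lambda}\big(a(V-s)\phi_{xx}-b\phi_x\big)p .
\]
On the right we insert the identity
\[
\frac{U(V-s)}{U-\lambda}=V+\frac{\lambda(V-U)}{U-\lambda}+(\lambda-s)\frac U{U-\lambda}.
\]
The first term contributes $\iint\bar q\phi_{xx}=\iint(\bar q-\bar q(0))\phi_{xx}$, which is small. The second is controlled by $\Delta$ and the third by $g_\lambda$. Dividing by $|Q_r|$ and using \eqref{w22}, we obtain
\begin{multline}\label{rep}
\Big|\langle f,g_\lambda\rangle_r-\int g_\lambda(-1,x)\,S_sf\,dx\Big|\\
\le Cr^{-3/2}\Big(\frac{\sqrt\varepsilon}{\dist(\lambda,J_0)}+|\lambda-s|\,\norm{e^{-|x|}g_\lambda}_{L^2}\Big)\norm f_r .
\end{multline}

\emph{Step 2: $F$ grows more slowly than any power.} Let $s\in J_1=[(4\Lambda)^{-1},(2\Lambda)^{-1}]$, so that $1\le G_s\le2$. Apply \eqref{rep} with $\lambda=s$ and $f=1$. The right side is $O(r^6)$. By Proposition \ref{lin} (a), it follows that $C^{-1}\le F\le C$ on $J_1$ when $r$ is small.

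By Proposition \ref{lin} (c), the function $\log|F|/\log(1/r)$ is harmonic on $\mathcal U$, and it is at most $2$ for small $r$. Take any sequence of configurations that satisfy our hypotheses, with $r\to0$. By Harnack's theorem, a subsequence of these harmonic functions converges locally uniformly on $\mathcal U$. The limit is real analytic and vanishes on $J_1$, so it vanishes on $J$. Therefore, if $r_0=r_0(\Lambda)$ is small enough,
\begin{equation}\label{subpoly}
F(s)\le r^{-\gamma/2}\qquad\text{for all }s\in J.
\end{equation}

\emph{Step 3: the argument of $G$ is nearly constant.} Put $\varphi=r^5$ and $\lambda=se^{i\varphi}$, $s\in J$. Then $|v-\lambda|\ge(|v-s|+\varphi)/C$ for $v\in J_0$. Hence, for each $z$,
\begin{equation}\label{herg}
\int_J|G_\lambda|^2ds\le\frac C\varphi,\qquad\int_J\big(|G_\lambda|+|G_\lambda|^{-1}\big)ds\le C\log\frac1r .
\end{equation}
For the reciprocal we used the Nevanlinna representation
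\[
-\frac m{G_\lambda}=\lambda-\bar v+\int\frac{\varsigma(dv)}{v-\lambda}.
\]
Here $\varsigma$ is a positive measure on $J_0$, and $\bar v$ and $\varsigma(J_0)$ are the mean and variance of the probability measure $v\,\nu_z(dv)/m$.

Let $\kappa(s)=\int g_\lambda(-1,x)S_s1\,dx\in\mathbb C$. Insert Proposition \ref{lin} (b) and \eqref{subpoly} into \eqref{rep}, and take the supremum over real $f$ with $\norm f_r\le1$. This gives
\[
\norm{g_\lambda-\kappa(s)w_s}_r\le Cr^{\gamma/2}\int e^{-|x|}|g_\lambda(-1,x)|\,dx+Cr+Cr^{-3/2}\varphi\norm{e^{-|x|}g_\lambda}_{L^2}.
\]
By \eqref{herg},
\begin{equation}\label{ray}
\int_J\norm{g_\lambda-\kappa(s)w_s}_r\,ds\le Cr^{\gamma/2}\log(1/r).
\end{equation}
Let $\theta(s,z)=\arg G_\lambda(z)\in(0,\pi)$ and $\theta_0(s)=|\arg\kappa(s)|\in[0,\pi]$, with $\arg0=0$. Since $w_s\ge0$, the point $\kappa(s)w_s(z)$ lies on a ray that does not depend on $z$. Therefore
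\[
|\theta-\theta_0|\le\pi\min\Big(1,\frac{|g_\lambda-\kappa w_s|}{|g_\lambda|}\Big)\le\pi\,|g_\lambda-\kappa w_s|^{1/2}|g_\lambda|^{-1/2}.
\]
We have $\bar p\ge\frac12$ on $Q_r$. So the Cauchy--Schwarz inequality, \eqref{herg} and \eqref{ray} give
\begin{equation}\label{arg}
\frac1{|Q_r|}\int_{Q_r}\int_J|\theta(s,z)-\theta_0(s)|\,ds\,dz\le Cr^{\gamma/4}\log(1/r)\le Cr^{\gamma/5}.
\end{equation}

\emph{Step 4: from the argument to the leverage.} For $\lambda\notin J_0$, the function $(1-\lambda)G_\lambda(z)$ avoids $(-\infty,0]$. It equals $1$ at $0$ and $m(z)$ at infinity. Let $\Phi$ be its principal logarithm. Cauchy's formula gives
\[
\log m(z)=\frac1{2\pi i}\oint\Phi(\lambda)\frac{d\lambda}\lambda,
\]
where the contour is the positively oriented boundary of $\{|\lambda|\in J,\ |\arg\lambda|\le\varphi\}$. The two circular arcs contribute $O(\varphi)$. The values of $\Phi$ on the two segments are complex conjugates. Hence
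\[
\log m(z)=-\frac1\pi\int_J\big(\theta(s,z)+\arg(1-se^{i\varphi})\big)\frac{ds}s+O(\varphi).
\]
By \eqref{arg}, $\mo(\log m,Q_r)\le Cr^{\gamma/5}$.

Finally, $|\bar q-am\bar p|\le\Lambda\Delta$, so that $a=\bar q(0)/m+O(\varepsilon+\Delta)$ on $Q_r$. The average of $\Delta$ over $Q_r$ is at most $C\varepsilon r^{-3}$. This completes the proof.
\end{proof}

\begin{corollary}\label{holder}
Let $\alpha=\gamma H/(5H+80)$. Every calibrated $a$ has a version such that, for $z_0\in\OO$,
\[
|a(z)-a(z')|\le C\,(\ell\,d(z,z'))^\alpha,\qquad z,z'\in Q_{1/(4\ell)}(z_0).
\]
\end{corollary}
\begin{proof}
For $r=2^{-n}$, zoom at $(z_0,R)$ with $R=r^{16/H}/\ell$, and take $U=V_{-1}$. By Lemma \ref{zoom}, the hypotheses of Proposition \ref{core} hold with $Cr^{16}$ in place of $\varepsilon$. So for small $r$, in the original variables,
\[
\mo(a,Q_{rR}(z_0))\le Cr^{\gamma/5}=C(\ell rR)^\alpha .
\]
The radii $rR$ form a geometric sequence, so the bound extends to all radii up to $1/\ell$. Apply it in a slightly larger region of the same type, and use Campanato's criterion.
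\end{proof}

This proves the H\"older assertions of Theorem \ref{main} (i). We next transfer the regularity to the conditional density.

\begin{lemma}\label{dens}
Let $a$ be calibrated and $z_0\in\OO$. In the zoom at $(z_0,1/(4\ell))$, put $M=M_{-1}$. Then $p$ has a version such that, for $z,z'\in\overline Q_{1/2}$,
\[
\E\big[p(z)^2/M\big]\le C,\qquad\E\big[|p(z)-p(z')|^2/M\big]\le C\,d(z,z')^{2\alpha}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $P_\chi(t)$ be the mean of $P(t,\cdot)$ for the weight $\chi^2$. On the support of $\chi$ we have $|P-P_\chi|\le CM_t$. By It\^o's formula, the drift of $\int\chi^2(P-P_\chi)^2$ is at most
\[
-2(1-\rho^2)\int\chi^2aVp^2+CM_t\int\chi p .
\]
With \eqref{z2}, this gives $\E[\int_{Q_1}p^2\,|\,\G_{-1}]\le CM^2$. Hence $\E[\int_{Q_1}p^2/M]\le C$.

Write $[\xi]^2=\E[\xi^2/M]$ for a random variable $\xi$. Fix $z_1=(t_1,x_1)\in Q_{3/4}$. For $r\le\frac14$, let $[f]_r^2$ be the average of $[f(z)]^2$ over $Q_r(z_1)$. Put
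\[
N(r)=[p]_r,\qquad O(r)=\inf\{[p-\xi]_r:\ \xi\text{ is $\G_{t_1-r^2}$-measurable}\}.
\]
Let $A=a(z_1)V$. Let $Y$ solve the equation of Proposition \ref{spde} from $Y(t_1-r^2)=0$, without the term $bY_x$, and with
\[
(f_1,f_2,f_3)=\big(aV-A,\ b,\ \rho_t(\sqrt{2aV}-\sqrt{2A})\big)\,p\,\I_{Q_r(z_1)} .
\]
By scaling and Corollary \ref{holder}, $[Y_x]_r\le Cr^\alpha N(r)$. For $\xi$ as above, $h=p-Y_x-\xi$ solves
\[
dh=Ah_{xx}\,dt-\rho_t\sqrt{2A}\,h_x\,dB_t\qquad\text{in }Q_r(z_1).
\]
The coefficients do not depend on $x$. So the local energy inequality applies to the spatial mollifications of $h$ and to all their $x$-derivatives. With Sobolev's inequality it gives $r[h_x(z)]+r^2[h_{xx}(z)]\le C[h]_r$ on $Q_{r/2}(z_1)$. The equation then gives $[h(z)-h(z')]\le C[h]_r\,d(z,z')/r$ on that cylinder.

For $\vartheta<\frac12$, compare $p$ on $Q_{\vartheta r}(z_1)$ with $\xi+h(t_1-\vartheta^2r^2,x_1)$. This gives the first inequality below, and the second follows from the triangle inequality:
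\[
O(\vartheta r)\le C\vartheta\,O(r)+C_\vartheta r^\alpha N(r),\qquad N(\vartheta r)\le N(r)+C_\vartheta O(r).
\]
Fix $\vartheta$ with $C\vartheta\le\frac12\vartheta^\alpha$. Passing from $r$ to $\vartheta r$ multiplies $N+2C_\vartheta O$ by at most $1+2C_\vartheta^2r^\alpha$. Hence $N\le C$, and then $O(r)\le Cr^\alpha$. Campanato's criterion in $L^2(M^{-1}d\P)$ completes the proof.
\end{proof}

By continuity in $t$, this version is nonnegative and adapted, has mean $\bar p$, and is a density of $\mu_t$ for every $t$.

\subsection{Uniqueness and stability}

We compare a calibrated pair $(a,P)$ with any leverage function $\tilde a$ and any solution $\tilde P$ of the corresponding equation \eqref{fwd}. No regularity of $\tilde a$ is needed. Write $\delta a=\tilde a-a$, and likewise $\delta P$ and $\delta p$. Given $t_0<t_1$, $R>0$ and an interval $I$, put $\E_0=\E[\,\cdot\,|\G_{t_0}]$, $\hat I=[t_0,t_1]\times I$, and
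\begin{gather*}
\mathsf u(t,I)=\E\norm{\delta P(t)}_{L^2(I)},\qquad\mathsf y(I)=R^{-1}\,\E\Big[\big(\E_0\norm{\delta P}^2_{L^2(\hat I)}\big)^{1/2}\Big],\\
\mathsf d(I)=\norm{\E\tilde p-\bar p}_{L^2(\hat I)}+\norm{\tilde a\,\E[V\tilde p]-\bar q}_{L^2(\hat I)} .
\end{gather*}

\begin{proposition}\label{local}
There are $\vartheta\in(0,\frac1{32}]$ and $C$ with the following property. Let $z_0\in\OO$ with $t_0\ge0$, let $R\le\vartheta/\ell$, and let $t_1=t_0+hR^2\le T$ with $0<h\le1$. Put $I=(x_0-R,x_0+R)$ and $I^*=(x_0-2R,x_0+2R)$. Then
\begin{equation}\label{loc}
\bar p(z_0)\norm{\delta a}_{L^2(\hat I)}+\mathsf u(t_1,I)+\frac{\mathsf y(I)}{\sqrt h}\le C\big(\mathsf u(t_0,I^*)+\mathsf y(I^*)+\mathsf d(I^*)\big).
\end{equation}
\end{proposition}

\begin{proof}
All terms of \eqref{loc} scale alike, so we work in the zoom at $(z_0,R)$. The cell becomes $Q=[0,h]\times(-2,2)$. Let $\chi$ be the cutoff of Lemma \ref{dens}, and put $\mathsf d=\mathsf d(I^*)$,
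\[
\mathsf A=\norm{\chi\,\delta a}_{L^2(Q)},\qquad D^2=\norm{\delta P(0)}^2_{L^2(-2,2)}+\E_0\norm{\delta P}^2_{L^2(Q)} .
\]
Let $\eta=\vartheta^\alpha$. Until $\vartheta$ is fixed, constants do not depend on it.

\emph{Step 1: a random weight.} Put $U=V_0$, $p_*=p(0,0)$ and $\omega=\min(\Lambda,\Xi_0R^{2H})$, so that $\E_0|V_t-U|^2\le\omega^2$. Apply Lemma \ref{dens} at the original point $(t_1,x_0)$. It provides a $\G_0$-measurable $M>0$ with $\E M\le C$ and
\[
\E[|p(z)-p_*|^2/M]\le C\eta^2,\qquad z\in Q .
\]
In particular, $p_*$ is within $C\eta$ of $\frac12\mu_0([-1,1])$ in $L^1(\P)$. So \eqref{z3} gives $\E[\omega p_*]\le CR^H+C\eta\le C\eta$. Define, with $0/0=0$,
\[
Z=p_*+\eta\,(1+M+D/\E D).
\]
This variable is $\G_0$-measurable, with $1\le\E Z\le1+C\eta$ and $\E[D^2/Z]\le(\E D)^2/\eta$. Since $Z\ge\eta M$ and $(Z-p_*)^2/Z\le Z-p_*$, we have on $Q$
\begin{equation}\label{weight}
\E\frac{(p-Z)^2}Z\le C\eta,\qquad\E\frac{p^2}Z\le C,\qquad\E\frac{\omega^2p^2}Z\le C\eta .
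\end{equation}
Write $\norm f_Z^2=\E\int_Q\chi^2f^2/Z$.

\emph{Step 2: the energy inequality.} Put $k=V(\tilde a\,\delta p+\delta a\,p)$. Then
\[
d\,\delta P=(\partial_xk+Rk)\,dt-\rho\sqrt{2V}\big(\sqrt{\tilde a}\,\delta p+(\sqrt{\tilde a}-\sqrt a)p\big)\,dB_t .
\]
Apply It\^o's formula to $\norm{\chi\delta P}^2_{L^2}$. The quadratic terms in $\delta p$ add up to $-2(1-\rho^2)\int\chi^2\tilde aV\delta p^2$. By Young's inequality, for every bounded $\G_0$-measurable $w\ge0$,
\begin{multline}\label{energy}
\sup_{t\le h}\E\big[w\norm{\chi\delta P(t)}_{L^2}^2\big]+\E\Big[w\int_Q\chi^2\delta p^2\Big]\\
\le C\,\E[wD^2]+C\int_Q\chi^2\delta a^2\,\E[wp^2].
\end{multline}

\emph{Step 3: projection on $\G_0$.} Put $\Pi=\E_0\delta P$, $\varpi=\partial_x\Pi$ and $\kappa=\E_0k$. Then $\partial_t\Pi=\partial_x\kappa+R\kappa$, and
\begin{equation}\label{alg}
\varpi=\frac{\kappa-e}{\tilde aU}-\frac{\delta a}{\tilde a}Z,
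\end{equation}
where
\[
e=\tilde a\,\E_0[(V-U)\delta p]+\delta a\,\E_0[(V-U)p]+\delta a\,U\,\E_0[p-Z].
\]
Use the conditional Cauchy--Schwarz inequality, \eqref{weight}, and \eqref{energy} with $w=\omega^2/Z$. This gives
\begin{equation}\label{err}
\norm e_Z^2\le C\eta^{-1}(\E D)^2+C\eta\,\mathsf A^2 .
\end{equation}
Testing the equation for $\Pi$ against $\chi^2\Pi/Z$ gives
\[
\E\int_Q\chi^2\frac{\varpi\kappa}Z\le\E[D^2/Z]+C\,\E[D^2/Z]^{1/2}\norm\kappa_Z .
\]
Insert \eqref{alg} on the left. In the last term the weight cancels, and what remains is $-\int_Q\chi^2(\delta a/\tilde a)\,\E\kappa$. Since $\E\kappa=\tilde a\,\E[V\tilde p]-\bar q$, this term is $O(\mathsf A\mathsf d)$. Hence
\[
\norm\kappa_Z^2\le C\big(\norm e_Z^2+\eta^{-1}(\E D)^2+\mathsf A\mathsf d\big).
\]
Next take expectations in \eqref{alg}. Since $\E\varpi=\E\tilde p-\bar p$ and $1\le\E Z\le C$, we get $\mathsf A\le C(\mathsf d+\norm\kappa_Z+\norm e_Z)$. Together with \eqref{err}, these bounds give
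\[
\mathsf A^2\le C\big(\mathsf d^2+\mathsf A\mathsf d+\eta^{-1}(\E D)^2+\eta\,\mathsf A^2\big).
\]
Now fix $\vartheta$ so that $C\eta\le\frac12$. Then $\mathsf A\le C(\E D+\mathsf d)$. By \eqref{energy} with $w=1/Z$,
\[
\sup_{t\le h}\E\big[\norm{\chi\delta P(t)}^2_{L^2}/Z\big]\le C(\E D+\mathsf d)^2 .
\]
Since $\E Z\le C$, the Cauchy--Schwarz inequality bounds the other two terms on the left of \eqref{loc} by $C(\E D+\mathsf d)$. Finally, $\E D\le\mathsf u(t_0,I^*)+\mathsf y(I^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)--(iii)]
For (i), it remains to estimate $\partial_xa$. Take $\tilde a(t,x)=a(t,x+y)$ and $\tilde P(t,x)=P(t,x+y)$, which again solve \eqref{fwd}. Fix a cell and let $|y|\le R$. By Lemma \ref{dens}, the terms $\mathsf u$ and $\mathsf y$ on the right of \eqref{loc} are $O(|y|)$. So is $\mathsf d$, because $\bar p$ and $\bar q$ are smooth for $t>0$. Hence the difference quotients of $a$ are bounded in $L^2_{\rm loc}$.

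For (ii) and (iii), let $\tilde P=P^{\tilde a}$. Apply \eqref{loc} on the intervals $I_j=((j-1)R,(j+1)R)$ with $|j|\le N$, where $R\le\vartheta/\ell(NR)$. Up to one point, $I_j^*=I_{j-1}\cup I_{j+1}$. Sum with the weights $2^{-|j|}$. There is $h_0>0$, independent of $N$ and $R$, such that for $h\le h_0$ the terms $\mathsf y(I_j)$ with $|j|\le N$ are absorbed on the left. Put
\[
\mathcal N(t)=\sum_{|j|\le N}2^{-|j|}\mathsf u(t,I_j),\qquad\mathcal T=2^{-N}\sup_{t,\ |x|\ge NR}\E[\delta P(t,x)^2]^{1/2}.
\]
Using \eqref{res}, we obtain for $t_1-t_0\le h_0R^2$
\begin{multline}\label{step}
\sum_{|j|\le N}2^{-|j|}\bar p(t_0,jR)\norm{\delta a}_{L^2(\hat I_j)}+\mathcal N(t_1)\\
\le C\big(\mathcal N(t_0)+\norm{\RR(\tilde a)}_{L^2}+\mathcal T\big).
\end{multline}

In case (L), take $R=\vartheta/\ell_0$. We have $\mathcal N(0)=0$ and $\mathcal T\le2^{-N}$, and a fixed number of steps covers $[0,T]$. Iterate \eqref{step} and let $N\to\infty$. This proves (iii), and hence uniqueness.

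In case (D), work in the region (O2). Suppose that $\tilde a$ is calibrated and equals $a$ up to a time $t'\ge t_*$. Then $\mathcal N(t')=0$. For large $L$, take $R=\vartheta/\ell(L)$ and $N=\lfloor L/R\rfloor$. Lemma \ref{cond} (ii) gives $\mathcal T\le Ce^{-L^2/C}$. An interval $[t',t'+\tau]\subset[0,T]$ is covered by $1+C\tau L^2$ steps. Iterating \eqref{step}, we find for each fixed $K\ge1$
\[
\norm{\delta a}_{L^2([t',t'+\tau]\times[-K,K])}\le C_K\exp\big(CKL+C\tau L^2-L^2/C\big).
\]
The constant $C$ does not depend on $K$, $L$ or $t'$. If $\tau\le1/(2C^2)$, the right side tends to zero as $L\to\infty$. So $\tilde a=a$ up to time $t'+\tau$, and finitely many repetitions reach $T$.

Finally, if $V$ is deterministic on $[0,t_*]$, every calibrated function equals $c/V$ there.
\end{proof}

\subsection{Strong solutions}

The next lemma is the Yamada--Watanabe argument, in the form used by Le Gall \cite{LG} for coefficients with Sobolev-type regularity.

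\begin{lemma}\label{yw}
Let $a$ be the continuous version of a calibrated leverage function. For $i=1,2$ and $n\ge1$, let $X^{i,n}$ start from $X_0$ and satisfy \eqref{sde} with $a(t,X_t)$ replaced by an adapted process $a_t^{i,n}\in J_0$. If
\[
\E\int_0^T|a^{i,n}_t-a(t,X^{i,n}_t)|\,dt\to0\qquad(i=1,2),
\]
then $\sup_t|X^{1,n}_t-X^{2,n}_t|\to0$ in probability.
\end{lemma}
\begin{proof}
Stop both processes when one of them is outside $[-K,K]$. The probability that this happens by time $T$ is small for large $K$, uniformly in $n$. The stopped process $Y=\exp X^{1,n}-\exp X^{2,n}$ is a bounded martingale, and
\[
d\langle Y\rangle_t\le C\Big(k(t)|Y_t|+\sum_i|a_t^{i,n}-a(t,X_t^{i,n})|\Big)dt,\qquad k(t)=1+\int_{-K}^K|\partial_xa|^2dx .
\]
For $\varepsilon>0$, choose $\psi\in C^2$ with $|y|-\varepsilon\le\psi(y)\le|y|$ and $0\le\psi''(y)\le\min(\varepsilon/|y|,C_\varepsilon)$. Apply It\^o's formula to $\psi(Y)$ on $[s,T]$, where $s>0$. Since $\E|Y_s|\le C\sqrt s$,
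\[
\limsup_n\E|Y_T|\le\varepsilon+C\sqrt s+C\varepsilon\int_s^Tk(t)\,dt .
\]
The integral is finite by Theorem \ref{main} (i). Let $\varepsilon\to0$, then $s\to0$, and use Doob's inequality.
\end{proof}

To construct a calibrated function, we first treat a variance that takes finitely many values and is constant in time.

\begin{lemma}\label{finite}
Let $0<t_0<t_1\le T$ and $v_1,\dots,v_m\in[\underline v,\overline v]$. Let $p_i^0\ge0$ satisfy $\sum_ip^0_i=\bar p(t_0,\cdot)$. Then there are functions $p_i\ge0$ on $[t_0,t_1]\times\R$ with $\sum_ip_i=\bar p$ such that, in the sense of distributions,
\[
\partial_tp_i=(\partial_{xx}+\partial_x)(av_ip_i),\qquad p_i(t_0)=p_i^0,\qquad a=\bar q\Big/\sum_iv_ip_i .
\]
\end{lemma}
\begin{proof}
The proof is in Appendix \ref{app3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iv)]
Let $t_k=kT/n$. Put $V^n=1$ on $[0,t_1)$. On $[t_k,t_{k+1})$, $k\ge1$, let $V^n$ be $V_{t_k}$ rounded to a finite grid $\{v_i\}\subset[\underline v,\overline v]$ of mesh at most $1/n$. Then $V^n\to V$ in $L^1(dt\times d\P)$.

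We construct $a^n$, calibrated for $V^n$, by induction on $k$. On $[0,t_1)$ take $a^n=c$. On $[t_k,t_{k+1})$ take the function of Lemma \ref{finite} for the data $p_i^0\,dx=\E[\I_{E_i}\mu^n_{t_k}]$, where $E_i=\{V^n_{t_k}=v_i\}$. The functions $\E[\I_{E_i}P^n]$ and $\int_{-\infty}^xp_i$ solve the same linear equation with the same initial value. By Proposition \ref{spde} they are equal, so $a^n$ is calibrated on this interval.

Fix a compact set in $(0,T]\times\R$ and a small $r=2^{-j}$. For $z_0$ in this set, zoom the $n$th solution at $(z_0,R)$ with $R=r^{16/H}$, and take $U=V_{-1}$. The proof of Lemma \ref{zoom} for (O3) applies to the local mass $M^n$. Since $M^n\le C/R$, it gives
\[
\int_{-1}^0\E[|V^n_t-U|M^n_t]\,dt\le CR^H+CR^{-3}\norm{V^n-V}_{L^1}.
\]
By Proposition \ref{core}, $\mo(a^n,Q_{rR}(z_0))\le Cr^{\gamma/5}$ for all large $n$, uniformly in $z_0$. Thus these $a^n$ lie within $Cr^{\gamma/5}$, in $L^1$ of the compact set, of a bounded set of step functions on a fixed grid. As $r$ is arbitrarily small, $(a^n)$ is relatively compact in $L^1_{\rm loc}$. By Lemma \ref{cond} (i), every limit point is calibrated for $V$.

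Now let $a$ be any calibrated function. Its spatial mollifications are Lipschitz in $x$, so they define strong solutions of \eqref{sde}. They converge to $a$ locally uniformly on $(0,T]\times\R$. By Lemma \ref{yw}, the solutions form a Cauchy sequence for uniform convergence in probability, and the limit is a strong solution for $a$. The same lemma, with constant sequences, shows that every weak solution equals it. The remaining assertions follow from part (ii).
\end{proof}

\section{Exotic derivatives}

LSV models are calibrated to European options in order to price path dependent ones. By Theorem \ref{main}, these prices are well defined. They are also the limit of any procedure that keeps the leverage function in $J_0$ and drives its residual to zero.

\begin{corollary}
Suppose that Assumption \ref{ass} holds in case (L), and let $X$ be the solution of \eqref{MV}. Let $a^n$ be leverage functions with $\norm{\RR(a^n)}_{L^2}\to0$, and let $X^n$ be corresponding weak solutions of \eqref{sde}. Then $\sup_t|X_t^n-X_t|\to0$ in probability. In particular, $\E\,G(X^n)\to\E\,G(X)$ for every bounded Borel payoff $G$ on $C([0,T];\R)$ that is almost surely continuous at $X$.
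\end{corollary}
\begin{proof}
By \eqref{res}, the marginal densities of $X^n$ are bounded in $L^2_{\rm loc}$. By Theorem \ref{main} (iii) and tightness, $\E\int_0^T|a^n-a|(t,X^n_t)\,dt\to0$. Apply Lemma \ref{yw}.
\end{proof}

\begin{remark}
(i) In the language of \cite{GL}, the constraint set formed by the calibrated LSV models with a given variance process is a single point in case (L). No cost function is needed to select the model.

(ii) In case (D), the constants of Proposition \ref{local} degenerate as $t_*\to0$. We do not know whether two solutions can separate at time zero when $V$ is random from the start. Uniqueness for unbounded $V$, and for $|\rho|=1$, is also left open.
\end{remark}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{cond}}\label{app1}

(i) The difference $P^n-P$ solves the equation of Proposition \ref{spde} with $A=b=a^nV^n$ and
\[
f_1=f_2=(a^nV^n-aV)p,\qquad f_3=\rho\big(\sqrt{2a^nV^n}-\sqrt{2aV}\big)p .
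\]
These tend to zero in the weighted $L^2$ space by dominated convergence.

(iii) Let $\mu_t$ be the law of $X_t$ given $\G_t$, and put $A=aV$. A bounded $\GG$-martingale remains a martingale on the extension and is orthogonal to $B^\perp$. Multiplying It\^o's formula by such martingales gives, for $\phi\in C_b^2$,
\[
d\mu_t(\phi)=\mu_t\big(A(\phi''-\phi')\big)\,dt+\rho\,\mu_t\big(\sqrt{2A}\,\phi'\big)\,dB_t .
\]
Let a superscript $\varepsilon$ denote convolution with a nonnegative mollifier. The distribution function $Y$ of $\mu_t$ satisfies
\[
dY^\varepsilon=(\partial_x+1)(A\mu)^\varepsilon\,dt-\rho\,(\sqrt{2A}\,\mu)^\varepsilon\,dB_t .
\]
By the Cauchy--Schwarz inequality, $((\sqrt A\mu)^\varepsilon)^2\le\mu^\varepsilon(A\mu)^\varepsilon$. Since $0\le Y^\varepsilon\le1$, the drift of $\int(Y^\varepsilon)^2\sech^2x\,dx$ is at most
\[
C-2(1-\rho^2)\Lambda^{-2}\int(\mu^\varepsilon)^2\sech^2x\,dx .
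\]
So $\mu^\varepsilon$ is bounded in the weighted $L^2$ space. Hence $Y$ solves \eqref{fwd} in the class of Proposition \ref{spde}, and $Y=P$.

(ii) For $a$ Lipschitz in $x$, equation \eqref{sde} has a strong solution, and $\P(|X_t-X_0|\ge L)\le Ce^{-L^2/C}$ with $C=C(\Lambda,T)$. So the claim follows from (iii). The general case follows by approximation, using (i). \qed

\subsection{Proof of Lemma \ref{market}}\label{app2}

The bound on $\partial_t\bar p$ follows from the Gaussian estimates for derivatives of the fundamental solution \cite{Fr}. The density solves $\partial_t\bar p=c\bar p_{xx}+(2c_x+c)\bar p_x+k\bar p$ with $k=c_{xx}+c_x$. By the Feynman--Kac formula,
\begin{equation}\label{fk}
\bar p(t,x)=\E\,\Psi,\qquad\Psi=\bar p(t-\tau,\xi_\tau)\exp\int_0^\tau k(t-u,\xi_u)\,du .
\end{equation}
Here $\xi$ starts at $x$, has bounded drift, and has volatility $\sigma(t-u,\xi_u)$. In the coordinate $\int_0^xdy/\sigma(t-u,y)$ it has unit volatility and a Lipschitz drift. So the derivative $\xi'_u=\partial_x\xi_u$ is bounded by a deterministic constant.

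In case (L), take $\tau=t$. Then \eqref{fk} gives $C^{-1}p_0\le\bar p\le Cp_0$. Also $|\partial_x\Psi|\le C\Psi$, so $|\partial_x\log\bar p|\le C$.

In case (D), we have $C^{-1}e^{-Cx^2}\le\bar p\le C$ for $t\ge t_*/4$, by \cite{Ar}. Let $t\ge t_*/2$ and $\tau=t_*/4$. If $w$ is the Brownian motion driving $\xi$, Bismut's formula gives $\partial_x\bar p=\E[\Psi N]$ with
\[
N=\frac1\tau\int_0^\tau\frac{\xi'_u}{\sigma}\,dw_u+\int_0^\tau\Big(1-\frac u\tau\Big)k_x\,\xi'_u\,du .
\]
The variable $N$ has Gaussian tails and $0\le\Psi\le C$. Hence $|\partial_x\bar p|\le L\bar p+Ce^{-L^2/C}$ for every $L>0$. Taking $L$ to be a large multiple of $1+|x|$ gives $|\partial_x\log\bar p|\le C(1+|x|)$.

Let $\ell_1=C$ in case (L) and $\ell_1=C(1+|x_0|)$ in case (D). It follows that
\[
|\bar p(t,x)/\bar p(t,x_0)-1|\le e^{\ell_1|x-x_0|}-1 .
\]
In case (D) we use the gradient bound for $|x-x_0|\le1+|x_0|$, and the two-sided bound on $\bar p$ otherwise. Insert this estimate in \eqref{fk}, between the times $t$ and $t_0$. It gives
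\[
|\bar p(z_0)/\bar p(t,x_0)-1|\le C\ell_1\sqrt{t_0-t}\qquad\text{if }\ell_1\sqrt{t_0-t}\le1 .
\]
This extends to negative times in case (L), where $\bar p$ does not depend on $t$. Multiply the two estimates and take $\ell$ to be a large multiple of $\ell_1$. This proves the claim for $\bar p$. The claim for $\bar q$ follows because $\log c$ is Lipschitz. \qed

\subsection{Proof of Lemma \ref{finite}}\label{app3}

We discretise in space and use an entropy estimate, as is customary for cross-diffusion systems \cite{Ju}. Let $x_j=j\varepsilon$ for $|j|\le\varepsilon^{-2}$. Let $\psi_j$ be the continuous function that equals $1$ at $x_j$ and $0$ at the other nodes, is affine in $e^x$ between nodes, and is constant beyond the extreme nodes. Then $\sum_j\psi_j=1$ and $\psi_j''-\psi_j'=\sum_k\Gamma_{kj}\delta_{x_k}$. The matrix $\Gamma$ is tridiagonal with zero row sums, and
\[
\Gamma_{k,k+1}=(e^\varepsilon-1)^{-1},\qquad\Gamma_{k,k-1}=(1-e^{-\varepsilon})^{-1}.
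\]
Put $n_j=\int\psi_j\bar p\,dx$ and $\bar q_k=\bar q(t,x_k)$, so that $\dot n_j=\sum_k\bar q_k\Gamma_{kj}$. Consider the finite system
\[
\dot p_{ij}=\sum_k\frac{\sum_lp_{lk}}{n_k}\,\bar q_k\,w_{ik}\,\Gamma_{kj},\qquad w_{ik}=\frac{v_ip_{ik}}{\sum_lv_lp_{lk}},
\]
with $p_{ij}(t_0)=(1-\varepsilon)\int\psi_jp_i^0+\varepsilon n_j/m$. Its solution stays positive, since $\dot p_{ij}\ge-C_\varepsilon p_{ij}$. The sums $\sum_ip_{ij}$ solve a linear system that is also solved by $n_j$, so they equal $n_j$. Hence the solution is global.

Put $f_{ij}=p_{ij}/n_j$ and $m_j=\sum_iv_if_{ij}$, so that $f_{ij}=w_{ij}m_j/v_i$. The entropy $\mathcal E=\sum_{i,j}p_{ij}\log f_{ij}$ lies in $[-\log m,0]$. Since $\sum_j\dot p_{ij}=0$,
\[
\dot{\mathcal E}=\sum_{i,j}\dot p_{ij}\log f_{ij}=-\sum_{k\ne j}\bar q_k\Gamma_{kj}\sum_iw_{ik}\log\frac{w_{ik}}{w_{ij}}+\sum_j\dot n_j\log m_j .
\]
The last sum is bounded by $C\norm{\partial_t\bar p}_{L^1}$. Pinsker's inequality therefore gives
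\[
\int_{t_0}^{t_1}\sum_{i,k}\frac{\bar q_k}\varepsilon\,|w_{i,k+1}-w_{ik}|^2\,dt\le C .
\]
The vectors $(f_{ik})_i$ and $(w_{ik})_i$ are Lipschitz functions of each other. So the functions $f_i^\varepsilon=\sum_jf_{ij}\psi_j$, which take values in $[0,1]$, are bounded in $L^2_tH^1_{\rm loc}$.

For a test function $\phi$ we have $\int\phi\,\bar pf_i^\varepsilon\,dx=\sum_j\phi(x_j)p_{ij}+O(\varepsilon)$, and
\[
\frac d{dt}\sum_j\phi(x_j)p_{ij}=\varepsilon\sum_k\bar q_k\,w_{ik}\,(\phi''-\phi')(x_k)+O(\varepsilon).
\]
The right side is bounded. So, along a subsequence, $f_i^\varepsilon(t,\cdot)$ converges weakly for every $t$ to some $f_i(t,\cdot)$. By the $H^1$ bound, the convergence is strong in $L^2_{\rm loc}([t_0,t_1]\times\R)$. Passing to the limit in the last display shows that $p_i=\bar pf_i$ has the required properties. \qed

\end{document}
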